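\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prb}{Problem}
\newtheorem{que}[prb]{Question}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\SA{\mathrm{SA}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\eps{\varepsilon}

\begin{document}

\title[Semigroup membership in $\SL_3(\Z)$]%
{Unimodular $3\times 3$ matrices: \\ The semigroup membership problem via gain graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $\SL_3(\Z)$ contains a finitely generated submonoid with undecidable membership problem. This settles the
one remaining dimension: the semigroup membership problem for $\SL_n(\Z)$ is decidable if and only if $n\leq 2$. The submonoid
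lies in the special affine group $\Z^2\rtimes\SL_2(\Z)$, where the subgroup membership problem and the identity problem are both
known to be decidable, and such a submonoid exists in every subgroup of finite index of either group. We describe equalities between long products by gain graphs and chains of coset
constraints, which also appear in Dolinka's treatment of free idempotent generated semigroups. The main step shows that a chain of such constraints over $\Z$, however long, can be expressed by a single equation
in $\Z^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a group of integer matrices. Given finitely many elements $A_1,\dots,A_s$ of $G$ and a further element $B$, one may ask
whether $B$ is a product of the $A_i$, with repetitions allowed. This is the \emph{semigroup membership problem} for $G$. It is
also called the \emph{submonoid membership problem} when the empty product is admitted; the distinction will not matter here.
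Allowing the inverses of the $A_i$ as factors gives the \emph{subgroup membership problem}, and asking whether some non-empty product
equals the identity matrix gives the \emph{identity problem}. We refer to \cite{Dong2,Lo} for surveys.

Membership in matrix semigroups was among the first algebraic problems to be proved undecidable, by Markov \cite{Ma}. Since
$\SL_4(\Z)$ contains the direct product $F_2\times F_2$ of two free groups, a theorem of Mihailova \cite{Mih} shows that even
subgroup membership is undecidable in $\SL_n(\Z)$ for $n\geq 4$. Bell and Potapov \cite{BP} proved the same for the identity
problem. At the other end, $\SL_2(\Z)$ is virtually free. Its semigroup membership problem is decidable, by Choffrut and
Karhum\"aki \cite{CK}, and is in fact NP-complete \cite{BHP}.

The case of $\SL_3(\Z)$ has stayed open; see \cite{Dong2,KNP}. Undecidability for arbitrary $3\times 3$ integer matrices goes back
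to Paterson \cite{Pa}, who encoded the Post correspondence problem using matrices that are not invertible over $\Z$. Ko, Niskanen and
Potapov \cite{KNP} showed that the monoid of pairs of words, on which such encodings rest, does not embed in $\SL_3(\Z)$, and they
regarded this as evidence for decidability. The results obtained for subgroups of $\SL_3(\Z)$ pointed the same way. Semigroup
membership is decidable in the Heisenberg group \cite{COSW}, and so is membership in its rational subsets \cite{Bo}. The closest
earlier work is that of Dong \cite{Dong1} on the special affine group
$$
\SA_2(\Z)=\Z^2\rtimes\SL_2(\Z)\leq\SL_3(\Z).
$$
He proved that its identity problem is decidable, and left its semigroup membership problem open.

Our approach has a parallel in a different part of semigroup theory. Yang, Dolinka and Gould \cite{YDG} showed that an equality between
two long products in a free idempotent generated semigroup amounts to a chain of binary constraints on auxiliary group elements.
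Dolinka \cite{Do} recognised each constraint as the set of gains of walks in a finite gain graph, and hence as a coset in a direct
product of two groups. Cosets are closed under relational composition, so a \emph{given} chain collapses to a single coset, and this
leads to decidability results. Here a similar description of products serves the opposite purpose. If the chain is not given, but has
to be found along a walk in a finite directed graph, then cosets of cyclic subgroups of $\Z\times\Z$ can already carry out any
computation. The difficulty is that such a chain has unboundedly many constraints, while a matrix has only nine entries.

We overcome this in Section \ref{sec:chain}. The auxiliary integers of the chain are used, up to a constant factor, as the partial
quotients of a continued fraction, and the errors in the constraints determine the coefficients in a linear combination of its
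convergent vectors. Such a combination could vanish by accident, through carrying, but a positivity argument rules this out
(Theorem \ref{thm:vector}). In Section \ref{sec:gain} we realise the combination as the translation part of the gain of a walk
in a finite gain graph over $\SA_2(\Z)$. We deduce that $\SA_2(\Z)$, and therefore $\SL_3(\Z)$, has a fixed finitely generated
submonoid with undecidable membership problem (Theorem \ref{thm:main}), and that the same holds for all their subgroups of finite
index. The subgroup membership problem and the identity problem for $\SL_3(\Z)$ are not settled here; we return to them in the
final section.

Several ingredients are borrowed. The coding of two counters by one integer is due to Minsky \cite{Min}, and its use in
Collatz-like iterations to Conway \cite{Co}. Storing successive counter values as coefficients along a path is how Lohrey, Steinberg
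and Zetzsche \cite{LSZ} treat $\Z\wr\Z$, where the positions are linearly independent and no carrying occurs. Expansions with respect
to convergents go back to Ostrowski \cite{Os}. Permitting errors of one sign only, and catching them by a single final test, is familiar
from lower bounds for vector addition systems \cite{CLLLM}. Lastly, we remove the states of an automaton by a variant of a device of
Lohrey and Steinberg \cite{LS}.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and records the facts we need about affine maps, gain graphs and counter machines.

\subsection{The special affine group}\label{subsec:affine}

Vectors are columns. We write the elements of $\SA_2(\Z)$ as pairs $(v,g)$, with \emph{translation part} $v\in\Z^2$ and
\emph{linear part} $g\in\SL_2(\Z)$, so that
$$
(v,g)(v',g')=(v+gv',gg').
$$
The pair $(v,g)$ acts on $\Z^2$ by $x\mapsto gx+v$, and we identify it with the matrix
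$\left(\begin{smallmatrix} g&v\\ 0&1\end{smallmatrix}\right)\in\SL_3(\Z)$. Put
$$
u_1=\begin{pmatrix}1\\0\end{pmatrix},\quad u_0=\begin{pmatrix}0\\1\end{pmatrix},\quad
E_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad E_0=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
$$
The subscripts of $u$ and $E$ are always read modulo $2$. Thus for all integers $i,k$ we have
\begin{equation}\label{eq:E}
E_i^k u_i=u_i,\qquad E_i^k u_{i+1}=u_{i+1}+ku_i.
\end{equation}
It is classical that for every integer $r\geq 2$ the matrices $E_1^r$ and $E_0^r$ freely generate a free group (see
\cite[Section III.12]{LySc}). We denote this group by $\Gamma_r$, and set
$$
G_r=\Z^2\rtimes\Gamma_r\leq\SA_2(\Z).
$$

\subsection{Gain graphs and chains of cosets}\label{subsec:gain}

By a \emph{gain graph} over a group $G$ we mean a finite directed graph, possibly with loops and multiple arcs, in which every arc
carries an element of $G$, called its \emph{gain}. Walks follow the direction of the arcs. The gain of a walk is the product of the
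gains of its arcs, taken from left to right. The graph is \emph{two-way} if each arc from $p$ to $q$ is accompanied by an arc from
$q$ to $p$ with the inverse gain. Only two-way graphs occur in \cite{Do}, where the following is recorded as Lemma 3.5 and Theorem 3.6.

\begin{thm}\label{thm:twoway}
In a two-way gain graph, the gains of the closed walks at a vertex $p$ form a subgroup $W_p$, and a finite generating set of $W_p$ can
be computed. The set of gains of the walks from $p$ to $q$ is either empty or a right coset of $W_p$.
\end{thm}

A \emph{chain of cosets} is a system of conditions
$$
(x_0,x_1)\in C_0,\quad (x_1,x_2)\in C_1,\quad\dots,\quad (x_m,x_{m+1})\in C_m,
$$
where each $C_i$ is a coset of a subgroup of a direct product of two groups, the end terms $x_0,x_{m+1}$ are prescribed, and the
remaining terms are unknown. This is the form that the word problem takes in \cite[Section 3]{Do}. We shall meet two chains of cosets:
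one describes a computation, and the other describes the carries in an equation between vectors.

\subsection{Counter machines}\label{subsec:minsky}

A \emph{two-counter machine} has finitely many states, and two counters holding non-negative integers. It has finitely many
instructions, each leading from one state to another and concerning one of the counters. An instruction is an \emph{increment},
a \emph{decrement} (applicable only when the counter is positive), or a \emph{zero test} (applicable only when the counter is zero,
and changing neither counter). We write configurations as $(p;x,y)$. The following is Minsky's theorem \cite{Min}, with the machine made
to empty its counters before it stops.

\begin{thm}\label{thm:Minsky}
For every recursively enumerable set $Y$ of non-negative integers there is a two-counter machine, with states $p_{\mathrm{in}}$ and
$p_{\mathrm{out}}$, in which $(p_{\mathrm{out}};0,0)$ is reachable from $(p_{\mathrm{in}};2^s,0)$ if and only if $s\in Y$.
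\end{thm}

\section{Chains of cosets and a single vector equation}\label{sec:chain}

Call a pair $(\rho,\delta)$ of rational numbers \emph{admissible} if
$$
\rho\in\{1,2,3,\tfrac12,\tfrac13\},\qquad 6\delta,\ 6\delta/\rho\in\Z,\qquad |\delta|\leq 2,\qquad |\delta/\rho|\leq 2.
$$
Such a pair determines the set
$$
C(\rho,\delta)=\{(k,k')\in\Z\times\Z:\ k'=\rho k+\delta\},
$$
which, if non-empty, is a coset of an infinite cyclic subgroup of $\Z\times\Z$.

A \emph{coset automaton} $\cA$ is a finite directed graph with an initial and a terminal vertex, in which each arc $a$ is labelled by an
admissible pair $(\rho_a,\delta_a)$. We require that these two vertices be distinct and that exactly one arc $a_0$ leave the initial
vertex. We also require that $a_0$ be labelled by $(1,0)$ and not end at the terminal vertex.

A \emph{trial} for a positive integer $n$ consists of a walk $a_0a_1\dots a_m$ from the initial to the terminal vertex (so $m\geq 1$),
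together with arbitrary \emph{positive} integers $k_1,\dots,k_m$. Given a trial, we always put
$$
k_0=n,\qquad k_{m+1}=0,\qquad \rho_i=\rho_{a_i},\qquad \delta_i=\delta_{a_i},
$$
and we define its \emph{defects} by
$$
D_i=k_{i+1}-\rho_ik_i-\delta_i\qquad (0\leq i\leq m).
$$
The trial is \emph{successful} if all its defects are zero, that is, if it solves the chain of cosets
$(k_i,k_{i+1})\in C(\rho_i,\delta_i)$, $0\leq i\leq m$. We say that $\cA$ \emph{accepts} $n$ if there is a successful trial for $n$.

\begin{lem}\label{lem:accept}
For every recursively enumerable set $Y$ of non-negative integers there is a coset automaton which accepts $2^{2^s}$ if and only if
$s\in Y$.
\end{lem}

\begin{proof}
Take the machine from Theorem \ref{thm:Minsky}, and represent the counter values $(x,y)$ by $k=2^x3^y$. The vertices of $\cA$ are
the states of the machine, new initial and terminal vertices, and the auxiliary vertices introduced below. The arc $a_0$ leads to
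$p_{\mathrm{in}}$, and an arc labelled $(1,-1)$ leads from $p_{\mathrm{out}}$ to the terminal vertex.

Consider an instruction from $p$ to $q$, and let $\pi\in\{2,3\}$ be the prime belonging to its counter. For an increment we add an
arc from $p$ to $q$ labelled $(\pi,0)$, and for a decrement an arc labelled $(1/\pi,0)$. For a zero test we add, for each $j$ with
$1\leq j<\pi$, a path of length two from $p$ to $q$ through a new vertex, with labels $(1/\pi,j/\pi)$ and $(\pi,-j)$ in this order. All these
labels are admissible.

Starting from a positive integer $k$, the decrement arc leads to an integer exactly when $\pi$ divides $k$. The path with index
$j$ can be followed through positive integers exactly when $k\equiv -j\pmod\pi$, and it then returns the value $k$. So one of the paths of
a zero test can be followed exactly when $\pi$ does not divide $k$. Finally, the arc into the terminal vertex produces $0$ exactly when $k=1$.
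Hence $\cA$ accepts $2^x$ if and only if $(p_{\mathrm{out}};0,0)$ is reachable from $(p_{\mathrm{in}};x,0)$.
\end{proof}

Our aim is to replace the $m+1$ equations $D_i=0$ by one equation in $\Z^2$. Given positive integers $K_1,\dots,K_m$, define
their \emph{convergent vectors} by
\begin{equation}\label{eq:d}
d_0=u_0,\qquad d_1=u_1,\qquad d_{i+1}=d_{i-1}+K_id_i\quad (1\leq i\leq m).
\end{equation}
For convenience we put $K_0=K_{m+1}=0$. The linear relations among these vectors are easy to describe.

\begin{lem}\label{lem:carry}
Let $z_0,\dots,z_{m+1}$ be integers. Then $\sum_{i=0}^{m+1}z_id_i=0$ if and only if there are integers $c_j$, with $c_j=0$ unless
$1\leq j\leq m$, such that
\begin{equation}\label{eq:carry}
z_i=c_{i+1}+K_ic_i-c_{i-1}\qquad (0\leq i\leq m+1).
\end{equation}
\end{lem}

\begin{proof}
For $1\leq j\leq m$ let $R_j\in\Z^{m+2}$ have the entries $1,K_j,-1$ in positions $j-1,j,j+1$, respectively, and zeros elsewhere.
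Then \eqref{eq:carry} says that $z=\sum_jc_jR_j$. By \eqref{eq:d}, every $R_j$ lies in the kernel of the map $z\mapsto\sum_iz_id_i$,
which proves sufficiency.

Conversely, let $z$ lie in this kernel. By subtracting integer multiples of $R_m,R_{m-1},\dots,R_1$ in turn, we can clear the entries
in positions $m+1,m,\dots,2$. What remains is an element of the kernel supported on positions $0$ and $1$. It is zero, because $d_0$ and
$d_1$ are linearly independent.
\end{proof}

We call the $c_j$ the \emph{carries}. In terms of the pairs $x_i=(c_{i-1},c_i)$, the system \eqref{eq:carry} is again a chain of
cosets: it places $(x_i,x_{i+1})$ in a coset of the graph of an automorphism of $\Z^2$, and both end terms are zero. The next result gives
conditions under which this chain has no solution other than zero. Notice that it requires no upper bound on the $z_i$.

\begin{pro}\label{pro:nocarry}
Let $K_1,\dots,K_m>18$, and let $z_0,\dots,z_{m+1}$ be integers such that $\sum_{i=0}^{m+1}z_id_i=0$. Assume that
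\begin{itemize}
\item[(i)] $z_i\geq -K_i/2$ for all $1\leq i\leq m$, and
\item[(ii)] $\sum_{i=0}^{m+1}h_iz_i=0$ for some positive real numbers $h_0,\dots,h_{m+1}$ satisfying
$\frac13\leq h_{i+1}/h_i\leq 3$ for all $0\leq i\leq m$.
\end{itemize}
Then $z_i=0$ for all $i$.
\end{pro}

\begin{proof}
Let $c_j$ be the carries provided by Lemma \ref{lem:carry}, and write $s_i=|c_{i-1}|+|c_{i+1}|$. We claim that
\begin{equation}\label{eq:lower}
z_i\geq K_i|c_i|-3s_i\qquad (0\leq i\leq m+1).
\end{equation}
If $c_i\geq 0$, this is immediate from \eqref{eq:carry}. Suppose that $c_i<0$. Then $1\leq i\leq m$ and $|c_i|\geq 1$, so (i) and
\eqref{eq:carry} give
$$
-\tfrac12K_i|c_i|\ \leq\ z_i\ \leq\ -K_i|c_i|+s_i.
$$
Comparing the outer terms, we get $K_i|c_i|\leq 2s_i$. Therefore
$$
z_i\ \geq\ -\tfrac12K_i|c_i|\ =\ K_i|c_i|-\tfrac32K_i|c_i|\ \geq\ K_i|c_i|-3s_i,
$$
and the claim is proved.

Now multiply \eqref{eq:lower} by $h_i$ and sum over $i$. Collecting the terms that involve each $|c_j|$, and using (ii), we obtain
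$$
0=\sum_{i=0}^{m+1}h_iz_i\ \geq\ \sum_{j=1}^m|c_j|\,(K_jh_j-3h_{j-1}-3h_{j+1})\ \geq\ \sum_{j=1}^m|c_j|\,h_j\,(K_j-18).
$$
Thus all carries are zero, and by \eqref{eq:carry} so are all $z_i$.
\end{proof}

We can now prove the principal result of this section.

\begin{thm}\label{thm:vector}
Let $N\geq 120$ be an integer. Consider a trial in a coset automaton, and let $d_0,\dots,d_{m+1}$ be the convergent vectors of the numbers
$K_i=Nk_i$, $1\leq i\leq m$. Then the trial is successful if and only if
\begin{equation}\label{eq:vector}
\sum_{i=0}^m D_i\,(d_i-\rho_i^{-1}d_{i+1})=0.
\end{equation}
\end{thm}

\begin{proof}
A successful trial clearly satisfies \eqref{eq:vector}. Conversely, assume \eqref{eq:vector}, and put
$$
z_0=6D_0,\qquad z_i=6(D_i-\rho_{i-1}^{-1}D_{i-1})\quad(1\leq i\leq m),\qquad z_{m+1}=-6\rho_m^{-1}D_m.
$$
By admissibility, both $6D_i$ and $6\rho_i^{-1}D_i$ are integers, so the $z_i$ are integers. Equation \eqref{eq:vector} says that
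$\sum_iz_id_i=0$. We verify the two conditions of Proposition \ref{pro:nocarry}.

For $1\leq i\leq m$, expanding the defects yields
\begin{equation}\label{eq:z}
\tfrac16z_i=k_{i-1}+k_{i+1}-(\rho_i+\rho_{i-1}^{-1})k_i-\delta_i+\rho_{i-1}^{-1}\delta_{i-1}.
\end{equation}
Since $k_{i-1},k_{i+1}\geq 0$ and $k_i\geq 1$, the right-hand side is at least $-6k_i-4\geq -10k_i$. Hence
$z_i\geq -60k_i\geq -K_i/2$, which is (i).

For (ii), set $h_0=1$ and $h_{i+1}=\rho_ih_i$ for $0\leq i\leq m$. Consecutive ratios lie between $\frac13$ and $3$, and
$$
\sum_{i=0}^{m+1}h_iz_i=6\sum_{i=0}^mD_i\,(h_i-\rho_i^{-1}h_{i+1})=0.
$$

As $K_i\geq 120$ for $1\leq i\leq m$, the proposition applies, and all $z_i$ vanish. From $z_0=0$ we get $D_0=0$, and then
$z_1=\dots=z_m=0$ gives $D_1=\dots=D_m=0$ in succession.
\end{proof}

\begin{rmk}
In a trial, the numbers $k_{i-1}$ and $k_{i+1}$ may be enormous compared with $k_i$. So $z_i$ need not be smaller than $K_i$, and uniqueness
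of Ostrowski-type expansions does not apply. What matters is that both neighbours enter \eqref{eq:z} with a positive sign.
\end{rmk}

\section{Gain graphs and the membership problem for $\SL_3(\Z)$}\label{sec:gain}

Throughout this section we fix a coset automaton $\cA$ and an integer $r\geq 2$. We construct a gain graph $\Delta$ over $G_r$ whose
walks evaluate the left-hand side of \eqref{eq:vector}, and then we turn $\Delta$ into a submonoid.

The vertices of $\Delta$ are two special vertices $\iota,\omega$, and all triples $(a,b,\eps)$ such that $ab$ is a walk of length two in
$\cA$ and $\eps\in\Z/2\Z$. Choose an integer $\ell\geq 60$ that is greater than the number of these vertices, and put
$$
N=r\ell\geq 120,\qquad X_i=E_i^N\in\Gamma_r.
$$
The subscript of $X$ is also read modulo $2$.

The expression \eqref{eq:vector} multiplies $k_i$ by the vector $d_{i+1}$, which itself depends on $k_i$. Such a quadratic term is
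produced by the powers of a single affine map.

\begin{lem}\label{lem:power}
Let $\lambda\in\Z$, $\eps\in\Z/2\Z$ and $y=\bigl(12u_{\eps+1}+(6N-\lambda)u_\eps,\ X_\eps\bigr)$. Then for all $k\geq 0$ we have
$$
y^k=\bigl(6k\,(u_{\eps+1}+X_\eps^ku_{\eps+1})-\lambda k\,u_\eps,\ X_\eps^k\bigr).
$$
\end{lem}

\begin{proof}
By \eqref{eq:E}, the translation part of $y^k$ is
\begin{align*}
\sum_{j=0}^{k-1}X_\eps^j\bigl(12u_{\eps+1}+(6N-\lambda)u_\eps\bigr)
&=\sum_{j=0}^{k-1}\bigl(12u_{\eps+1}+(6N(2j+1)-\lambda)u_\eps\bigr)\\
&=12k\,u_{\eps+1}+(6Nk^2-\lambda k)u_\eps.
\end{align*}
This is the stated vector, because $X_\eps^ku_{\eps+1}=u_{\eps+1}+Nku_\eps$.
\end{proof}

For a vertex $(a,b,\eps)$, let $y(a,b,\eps)$ be the element $y$ of Lemma \ref{lem:power} with $\lambda=6(\rho_b+\rho_a^{-1})$, and let
$$
t(b,\eps)=\bigl(-6\delta_b\,(u_\eps-\rho_b^{-1}u_{\eps+1}),\ I\bigr).
$$
By admissibility, both are elements of $G_r$. The arcs of $\Delta$ are as follows.
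\begin{itemize}
\item[(A1)] An arc from $\iota$ to each vertex of the form $(a_0,b,1)$, with gain $(0,I)$.
\item[(A2)] A loop at each vertex $(a,b,\eps)$, with gain $y(a,b,\eps)$.
\item[(A3)] An arc from each $(a,b,\eps)$ to each vertex of the form $(b,b',\eps+1)$, with gain $y(a,b,\eps)\,t(b,\eps)$.
\item[(A4)] An arc from $(a,b,\eps)$ to $\omega$ whenever $b$ ends at the terminal vertex of $\cA$, with gain $y(a,b,\eps)\,t(b,\eps)$.
\item[(A5)] Two loops at $\omega$, with gains $(0,X_0^{-1})$ and $(0,X_1^{-1})$.
\end{itemize}
For a positive integer $n$, write $v_n=6n(u_0-u_1)$.

\begin{thm}\label{thm:walks}
The following are equivalent for every positive integer $n$.
\begin{itemize}
\item[(1)] $\cA$ accepts $n$.
\item[(2)] Some walk from $\iota$ to $\omega$ in $\Delta$ has gain $(v_n,I)$.
\item[(3)] Some walk from $\iota$ to $\omega$ in $\Delta$ has a gain with translation part $v_n$.
\end{itemize}
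\end{thm}

\begin{proof}
A walk from $\iota$ to $\omega$ passes through vertices $(a_{i-1},a_i,i)$, $1\leq i\leq m$, where $a_0a_1\dots a_m$ is a walk in $\cA$ from the
initial to the terminal vertex. At the $i$th of these it takes the loop $k_i-1$ times, for some $k_i\geq 1$, and then leaves. It ends with any
sequence of loops at $\omega$. Thus every such walk determines a trial for $n$, and every trial for $n$ arises in this way. The gain of the walk is
\begin{equation}\label{eq:gain}
\Bigl(\prod_{i=1}^m y(a_{i-1},a_i,i)^{k_i}\,t(a_i,i)\Bigr)\cdot(0,g),
\end{equation}
where $g$ is an arbitrary, possibly empty, product of the matrices $X_0^{-1},X_1^{-1}$.

Let $d_0,\dots,d_{m+1}$ be the convergent vectors of the numbers $K_i=Nk_i$. Put $g_0=I$ and $g_i=g_{i-1}X_i^{k_i}$ for $1\leq i\leq m$.
We claim that
$$
g_iu_i=d_i,\qquad g_iu_{i+1}=d_{i+1}\qquad(0\leq i\leq m).
$$
This is clear for $i=0$. If it holds for $i-1$, then \eqref{eq:E} gives $g_iu_i=g_{i-1}u_i=d_i$ and, since $u_{i+1}=u_{i-1}$,
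$$
g_iu_{i+1}=g_{i-1}(u_{i-1}+Nk_iu_i)=d_{i-1}+K_id_i=d_{i+1}.
$$

Let $v$ be the translation part of \eqref{eq:gain}. The factors preceding $y(a_{i-1},a_i,i)^{k_i}$ have linear part $g_{i-1}$, and those
preceding $t(a_i,i)$ have linear part $g_i$. Hence, by Lemma \ref{lem:power},
$$
\tfrac16v=\sum_{i=1}^m k_i\bigl(d_{i-1}+d_{i+1}-(\rho_i+\rho_{i-1}^{-1})d_i\bigr)-\sum_{i=1}^m\delta_i\,(d_i-\rho_i^{-1}d_{i+1}).
$$
Compare this with
$$
\sum_{i=0}^m(k_{i+1}-\rho_ik_i-\delta_i)(d_i-\rho_i^{-1}d_{i+1}).
$$
For $1\leq i\leq m$, the coefficient of $k_i$ in the latter sum is $(d_{i-1}-\rho_{i-1}^{-1}d_i)-(\rho_id_i-d_{i+1})$, exactly as in
$\frac16v$. The terms involving $\delta_1,\dots,\delta_m$ agree as well. Since $k_{m+1}=0$, $\delta_0=0$, $\rho_0=1$ and $k_0=n$, the only
other term is $-n(d_0-d_1)=-\frac16v_n$. We conclude that
$$
v=v_n+6\sum_{i=0}^mD_i\,(d_i-\rho_i^{-1}d_{i+1}).
$$
By Theorem \ref{thm:vector}, $v=v_n$ if and only if the trial is successful. This proves that (3) implies (1).

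If (1) holds, take a successful trial and choose the final loops so that $g=g_m^{-1}$. The resulting walk has gain $(v_n,I)$, so (2) holds.
That (2) implies (3) is trivial.
\end{proof}

It remains to dispose of the vertices of $\Delta$. The device of \cite[Lemma 11]{LS} does this by adjoining a free factor to the whole group.
That is impossible inside $\SA_2(\Z)$, so we apply it to the linear parts only. The following property of $\Delta$ makes this sufficient.

\begin{lem}\label{lem:closed}
The gain of a non-empty closed walk in $\Delta$ has non-trivial linear part.
\end{lem}

\begin{proof}
No arc enters $\iota$, and the only arcs starting at $\omega$ are loops. So a closed walk either uses only arcs of types (A2) and (A3), or uses
only arcs of type (A5). Its linear part is accordingly a non-empty product of $X_0,X_1$, or of their inverses. Such a product is non-trivial
in the free group $\Gamma_r$.
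\end{proof}

Write $\alpha=E_1^r$ and $\beta=E_0^r$. The kernel of the homomorphism $\Gamma_r\to\Z/\ell\Z$ given by $\alpha\mapsto 0$, $\beta\mapsto 1$ has
the Schreier basis
\begin{equation}\label{eq:basis}
\beta^\ell,\qquad \beta^j\alpha\beta^{-j}\quad(0\leq j<\ell).
\end{equation}
Let $F=\langle\alpha,\beta^\ell\rangle$. It contains $X_1=\alpha^\ell$ and $X_0=\beta^\ell$, so all gains in $\Delta$ lie in $\Z^2\rtimes F$.
By the choice of $\ell$, we can assign to the vertices $p$ of $\Delta$ distinct elements $\kappa_p$ from among the $\beta^j\alpha\beta^{-j}$ with
$1\leq j<\ell$. We identify $\kappa_p$ with $(0,\kappa_p)\in G_r$. Let $\cM$ be the submonoid of $G_r$ generated by the finitely many elements
$$
\kappa_p\,x\,\kappa_q^{-1},\quad\text{where $x$ is the gain of an arc of $\Delta$ from $p$ to $q$.}
$$

\begin{pro}\label{pro:keys}
Let $x\in\Z^2\rtimes F$. Then $\kappa_\iota x\kappa_\omega^{-1}\in\cM$ if and only if $x$ is the gain of a walk from $\iota$ to $\omega$ in $\Delta$.
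\end{pro}

\begin{proof}
If $x$ is the gain of such a walk, then the product of the generators belonging to its arcs telescopes to $\kappa_\iota x\kappa_\omega^{-1}$.

Conversely, write $\kappa_\iota x\kappa_\omega^{-1}$ as a product of generators of $\cM$. Its linear part is $\kappa_\iota f\kappa_\omega^{-1}$ for
some $f\in F$. As $\iota\neq\omega$, the reduced form of this element in the basis \eqref{eq:basis} contains exactly two letters of the form
$\kappa_p^{\pm1}$. In particular, the product is non-empty.

Cut the corresponding sequence of arcs at every place where an arc does not start at the end of its predecessor. This yields non-empty walks
$\mathbf{w}_1,\dots,\mathbf{w}_s$, where $\mathbf{w}_j$ leads from $p_j$ to $q_j$, say, and $q_j\neq p_{j+1}$ for $j<s$. Let $x_j$ be the gain of
$\mathbf{w}_j$ and let $f_j\in F$ be its linear part. Then
\begin{equation}\label{eq:keys}
\kappa_\iota f\kappa_\omega^{-1}=\kappa_{p_1}f_1\kappa_{q_1}^{-1}\,\kappa_{p_2}f_2\kappa_{q_2}^{-1}\cdots\kappa_{p_s}f_s\kappa_{q_s}^{-1}.
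\end{equation}
Write each $f_j$ as a reduced word in $\alpha$ and $\beta^\ell$. No factor $\kappa_{q_j}^{-1}\kappa_{p_{j+1}}$ cancels. If $f_j$ is trivial, then
$p_j\neq q_j$ by Lemma \ref{lem:closed}, so $\kappa_{p_j}\kappa_{q_j}^{-1}$ does not cancel either. Hence the right-hand side of \eqref{eq:keys} is a
reduced word in the basis \eqref{eq:basis}, and it contains $2s$ letters of the form $\kappa_p^{\pm1}$.

It follows that $s=1$, $p_1=\iota$ and $q_1=\omega$. The original product is therefore $\kappa_\iota x_1\kappa_\omega^{-1}$, whence $x=x_1$.
\end{proof}

Putting the pieces together gives the main result of the paper.

\begin{thm}\label{thm:main}
Let $r\geq 2$, and let $Y$ be a recursively enumerable set of non-negative integers. Then there are a finitely generated submonoid $\cM$ of
$G_r\leq\SA_2(\Z)\leq\SL_3(\Z)$, a vector $w\in\Z^2$ and a matrix $g\in\Gamma_r$ such that, for all $s\geq 0$,
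$$
\begin{pmatrix} g&2^{2^s}w\\ 0&1\end{pmatrix}\in\cM\quad\text{if and only if}\quad s\in Y.
$$
In particular, each of $\SA_2(\Z)$ and $\SL_3(\Z)$ contains a fixed finitely generated submonoid with undecidable membership problem.
\end{thm}

\begin{proof}
Let $\cA$ be the coset automaton provided by Lemma \ref{lem:accept}, and construct $\Delta$ and $\cM$ as above. Put $w=6\kappa_\iota(u_0-u_1)$ and
$g=\kappa_\iota\kappa_\omega^{-1}$, so that
$$
\kappa_\iota\,(v_n,I)\,\kappa_\omega^{-1}=(nw,g).
$$
By Proposition \ref{pro:keys} and Theorem \ref{thm:walks}, this element belongs to $\cM$ if and only if $\cA$ accepts $n$. Now take $n=2^{2^s}$.
For the last assertion, let $Y$ be non-recursive.
\end{proof}

Since $g\neq I$, the theorem applies equally to the semigroup generated by the same matrices. Together with the decidability result of \cite{CK},
it completes the picture for the special linear groups over $\Z$.

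\begin{cor}
The semigroup membership problem for $\SL_n(\Z)$ is decidable if and only if $n\leq 2$.
\end{cor}

The freedom to choose $r$ gives the following extension.

\begin{cor}\label{cor:index}
Each of the following groups contains a finitely generated submonoid with undecidable membership problem:
\begin{itemize}
\item[(1)] every subgroup of finite index in $\SL_3(\Z)$ or in $\SA_2(\Z)$;
\item[(2)] $\Z^2\rtimes\Gamma$, for every $\Gamma\leq\GL_2(\Z)$ containing two unipotent matrices that do not commute.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to find a copy of some $G_r$, $r\geq 2$, in each group. The isomorphisms below are given by linear changes of
coordinates, so they are computable.

(1) A subgroup of finite index contains the $r$th powers of all elements of the ambient group, for some $r\geq 2$. It therefore contains
$(r\Z^2)\rtimes\Gamma_r$, which is isomorphic to $G_r$ via $(rv,g)\mapsto(v,g)$.

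(2) The two unipotent matrices fix linearly independent vectors $f_1,f_0\in\Z^2$, respectively. With respect to the basis $f_1,f_0$ of $\Q^2$ they
take the forms $\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\eta&1\end{smallmatrix}\right)$, with
$\xi,\eta$ non-zero rationals. Choose $r\geq 2$ such that $r/\xi$ and $r/\eta$ are integers. The corresponding powers of the two matrices act on the lattice
$\Z f_1\oplus\Z f_0$ as $E_1^r$ and $E_0^r$. Together with this lattice they generate a copy of $G_r$.
\end{proof}

There is also a dynamical formulation. An \emph{affine program} is a finite directed graph whose arcs are labelled by elements of $\SA_2(\Z)$.
Its configurations are pairs $(p,x)$, with $p$ a vertex and $x\in\Z^2$. An arc from $p$ to $q$ labelled $\sigma$ leads from $(p,x)$ to $(q,\sigma(x))$.

\begin{cor}\label{cor:program}
There is an affine program, with vertices $\iota$ and $\omega$, for which no algorithm decides, given $x\in\Z^2$, whether $(\omega,0)$ is reachable from
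$(\iota,x)$.
\end{cor}

\begin{proof}
Take the graph $\Delta$ belonging to a non-recursive set $Y$, and label each arc by the inverse of its gain. A walk with gain $(v,g)$ then sends $x$ to
$g^{-1}(x-v)$, which is $0$ exactly when $x=v$. Now apply the equivalence of (1) and (3) in Theorem \ref{thm:walks}.
\end{proof}

\begin{rmk}
It is essential that $\Delta$ is not two-way. For a two-way gain graph, Theorem \ref{thm:twoway} reduces the existence of a walk with a prescribed gain to
subgroup membership, and this is decidable in $\SA_2(\Z)$ (see \cite{Dong1}). In our proof, the direction of the loops (A2) is what keeps the numbers $k_i$
positive, and positivity is what gives condition (i) of Proposition \ref{pro:nocarry}.
\end{rmk}

\begin{rmk}
Undecidability of submonoid membership is usually proved by embedding $F_2\times F_2$ or the right-angled Artin group of a path on four vertices; see
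\cite{GN,LS}. Neither group embeds in $\SA_2(\Z)$. Indeed, the second contains $\Z^2*\Z$, and neither $F_2\times F_2$ nor $\Z^2*\Z$ has a non-trivial
abelian normal subgroup. A copy of either in $\SA_2(\Z)$ would thus meet the translations trivially, and so would embed in $\SL_2(\Z)$. This is impossible,
as $\SL_2(\Z)$ does not contain $\Z^2$.
\end{rmk}

\section{Open problems}\label{sec:prob}

We close with the questions that our method leaves unanswered. The first two are well known \cite{Dong2,KNP,Lo}.

\begin{que}
\begin{itemize}
\item[(1)] Is the identity problem decidable in $\SL_3(\Z)$?
\item[(2)] Is the subgroup membership problem decidable in $\SL_3(\Z)$?
\end{itemize}
\end{que}

Both problems are decidable in $\SA_2(\Z)$, so a proof of undecidability would have to leave that subgroup. For (1), it is tempting to add an arc from $\omega$
back to $\iota$. This creates closed walks with trivial linear part, however, so Lemma \ref{lem:closed} fails, and the errors of different trials may cancel
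one another.

Unipotent matrices enter our argument through Lemma \ref{lem:power}, and we do not know whether they can be avoided in Corollary \ref{cor:index}(2). Nor do we
know whether the vertices can be avoided in Corollary \ref{cor:program}, since Proposition \ref{pro:keys} relies on the linear part of the product being prescribed.

\begin{prb}
Determine the finitely generated groups $\Gamma\leq\GL_2(\Z)$ for which $\Z^2\rtimes\Gamma$ has decidable submonoid membership problem.
\end{prb}

\begin{que}
Is it decidable, given a finite subset of $\SA_2(\Z)$ and points $x,y\in\Z^2$, whether some product of the given maps sends $x$ to $y$?
\end{que}

\begin{thebibliography}{99}

\bibitem{BHP}
P. C. Bell, M. Hirvensalo, I. Potapov, The membership problem for subsemigroups of $\GL_2(\Z)$ is NP-complete,
\emph{Inform. and Comput.} \textbf{296} (2024), 105132.

\bibitem{BP}
P. C. Bell, I. Potapov, On the undecidability of the identity correspondence problem and its applications for word and matrix semigroups,
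\emph{Internat. J. Found. Comput. Sci.} \textbf{21} (2010), 963--978.

\bibitem{Bo}
C. Bodart, Membership problems in nilpotent groups, arXiv:2401.15504.

\bibitem{CK}
C. Choffrut, J. Karhum\"aki, Some decision problems on integer matrices, \emph{RAIRO Theor. Inform. Appl.} \textbf{39} (2005), 125--131.

\bibitem{COSW}
T. Colcombet, J. Ouaknine, P. Semukhin, J. Worrell, On reachability problems for low-dimensional matrix semigroups, in: \emph{Proc. ICALP 2019}.

\bibitem{Co}
J. H. Conway, Unpredictable iterations, in: \emph{Proc. 1972 Number Theory Conference}, Univ. Colorado, Boulder, 1972, pp. 49--52.

\bibitem{CLLLM}
W. Czerwi\'nski, S. Lasota, R. Lazi\'c, J. Leroux, F. Mazowiecki, The reachability problem for Petri nets is not elementary,
\emph{J. ACM} \textbf{68} (2021), Article 7.

\bibitem{Do}
I. Dolinka, Free idempotent generated semigroups: The word problem and structure via gain graphs, \emph{Israel J. Math.} \textbf{245} (2021), 347--387.

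\bibitem{Dong1}
R. Dong, The Identity Problem in the special affine group of $\Z^2$, in: \emph{Proc. LICS 2023}.

\bibitem{Dong2}
R. Dong, Recent advances in algorithmic problems for semigroups, \emph{ACM SIGLOG News} \textbf{10} (2023), no. 4, 3--23.

\bibitem{GN}
R. D. Gray, C.-F. Nyberg-Brodda, Membership problems in braid groups and Artin groups, arXiv:2409.11335.

\bibitem{KNP}
S.-K. Ko, R. Niskanen, I. Potapov, On the identity problem for the special linear group and the Heisenberg group, in: \emph{Proc. ICALP 2018}.

\bibitem{Lo}
M. Lohrey, Membership problems in infinite groups, in: \emph{Proc. Computability in Europe 2024}, Springer, 2024.

\bibitem{LS}
M. Lohrey, B. Steinberg, The submonoid and rational subset membership problems for graph groups, \emph{J. Algebra} \textbf{320} (2008), 728--755.

\bibitem{LSZ}
M. Lohrey, B. Steinberg, G. Zetzsche, Rational subsets and submonoids of wreath products, \emph{Inform. and Comput.} \textbf{243} (2015), 191--204.

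\bibitem{LySc}
R. C. Lyndon, P. E. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{Ma}
A. A. Markov, On certain insoluble problems concerning matrices, \emph{Dokl. Akad. Nauk SSSR} \textbf{57} (1947), 539--542.

\bibitem{Mih}
K. A. Mihailova, The occurrence problem for direct products of groups, \emph{Dokl. Akad. Nauk SSSR} \textbf{119} (1958), 1103--1105.

\bibitem{Min}
M. L. Minsky, Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines,
\emph{Ann. of Math. (2)} \textbf{74} (1961), 437--455.

\bibitem{Os}
A. Ostrowski, Bemerkungen zur Theorie der Diophantischen Approximationen, \emph{Abh. Math. Sem. Univ. Hamburg} \textbf{1} (1922), 77--98.

\bibitem{Pa}
M. S. Paterson, Unsolvability in $3\times 3$ matrices, \emph{Studies in Appl. Math.} \textbf{49} (1970), 105--107.

\bibitem{YDG}
D. Yang, I. Dolinka, V. Gould, A group-theoretical interpretation of the word problem for free idempotent generated semigroups,
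\emph{Adv. Math.} \textbf{345} (2019), 998--1041.

\end{thebibliography}

\end{document}
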